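\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{Orbit equivalence for Cantor minimal actions of finitely generated metabelian and amenable linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}

\newtheorem{defn}{Definition}[section]
\newtheorem{thm}[defn]{Theorem}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{lemma}[defn]{Lemma}

\begin{document}

\maketitle

\begin{abstract}
Let $G$ be a countable group with a nilpotent normal subgroup whose quotient is virtually solvable of finite Hirsch length. We prove that every free minimal action of $G$ on the Cantor set is orbit equivalent to an AF-relation, and hence to a $\Z$-action. This covers all finitely generated metabelian groups and all finitely generated amenable linear groups, including groups of infinite asymptotic dimension such as $\Z\wr\Z^{d}$.
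\end{abstract}

\section{Introduction and statement of results}

Let $X$ be a Cantor set, that is, a non-empty compact, metrizable, totally disconnected space without isolated points. Let $\varphi$ be an action of a countable group $G$ on $X$ by homeomorphisms. We write $gx$ for $\varphi^{g}(x)$. The action is free if no $g\neq e$ has a fixed point, and minimal if all orbits are dense. For a free action, the orbit relation
\[
R_{\varphi}=\{(x,gx)\mid x\in X,\ g\in G\}
\]
is in bijection with $X\times G$, and the product topology makes it an \'etale equivalence relation. An \'etale equivalence relation is an \emph{AF-relation} if it is an increasing union of compact open subrelations; see \cite{GPS2}.

For an \'etale relation $R$ on $X$, let $M(X,R)$ be the set of $R$-invariant probability measures. Let $D_{m}(X,R)$ be the quotient of $C(X,\Z)$ by the functions whose integral vanishes for all these measures. It is ordered by the classes of the non-negative functions and has the distinguished element $[1]$.

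\begin{defn}
Relations $(X,R)$ and $(X',R')$ are \emph{orbit equivalent} if some homeomorphism $h:X\to X'$ satisfies $h\times h(R)=R'$. A relation is \emph{affable} if it is orbit equivalent to an AF-relation.
\end{defn}

The ordered group $D_{m}$, with its distinguished element, is an invariant of orbit equivalence. The starting point of the subject is the following theorem of Giordano, Putnam and Skau \cite{GPS1,GPS2}.

\begin{thm}\label{thm:GPS}
Two minimal AF-relations on Cantor sets are orbit equivalent if and only if their invariants $(D_{m},D_{m}^{+},[1])$ are isomorphic. Each of them is orbit equivalent to a minimal $\Z$-action, and minimal $\Z$-actions are affable.
\end{thm}

Giordano, Matui, Putnam and Skau proved affability for minimal actions of $\Z^{2}$ \cite{GMPS1}, and then of all finitely generated abelian groups \cite{GMPS2}. It is conjectured that every free minimal Cantor action of a countable amenable group is affable. We prove this for the following groups. Recall that a virtually solvable group has \emph{finite Hirsch length} if it has a solvable subgroup of finite index in which each factor of the derived series has finite torsion-free rank.

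\begin{defn}
Let $\mathcal{C}$ be the class of countable groups $G$ having a nilpotent normal subgroup $N$ such that $G/N$ is virtually solvable of finite Hirsch length.
\end{defn}

No finiteness condition is placed on $N$. Our main result is the following.

\begin{thm}\label{thm:main}
Every free minimal action of a group in $\mathcal{C}$ on the Cantor set is affable. In particular, it is orbit equivalent to a minimal $\Z$-action.
\end{thm}

Together with Theorem \ref{thm:GPS}, this gives a classification.

\begin{thm}
Let $(X,R)$ and $(X',R')$ be minimal relations on Cantor sets, each of which is an AF-relation or comes from a free action of a group in $\mathcal{C}$. They are orbit equivalent if and only if
\[
(D_{m}(X,R),D_{m}(X,R)^{+},[1])\cong(D_{m}(X',R'),D_{m}(X',R')^{+},[1]),
\]
and this happens if and only if some homeomorphism $X\to X'$ carries $M(X,R)$ onto $M(X',R')$.
\end{thm}

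\begin{cor}
All free minimal Cantor actions of the following groups are orbit equivalent to $\Z$-actions:
\begin{enumerate}
\item finitely generated metabelian groups;
\item finitely generated amenable subgroups of $GL_{n}(k)$, for any field $k$;
\item wreath products $A\wr Q$, with $A$ countable nilpotent and $Q$ polycyclic;
\item countable virtually solvable groups of finite Hirsch length.
\end{enumerate}
\end{cor}

Only the second case needs comment. By the theorems of Tits and of Lie--Kolchin--Mal'cev \cite{T,W}, such a group has a normal subgroup of finite index whose commutator subgroup $N$ is nilpotent. The quotient by $N$ is finitely generated and virtually abelian.

Let us compare this with earlier work. The proofs in \cite{GMPS1,GMPS2} apply an absorption theorem once for each dimension. Recently, Glasner and Liu \cite{GL} showed that any minimal Cantor action of an amenable group has the same invariant measures as some minimal homeomorphism, but this does not match the orbits. On the side of descriptive set theory, Gao and Jackson \cite{GJ} introduced orthogonal markers for abelian groups, and these were extended to locally nilpotent groups in \cite{SS}. Conley, Jackson, Marks, Seward and Tucker-Drob \cite{CJMST} proved finite-dimensionality for free actions of polycyclic and related groups. Kang and Jackson \cite{KJ} construct continuous embeddings into tail equivalence for free actions which are increasing unions of finite-dimensional ones.

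Many finitely generated groups in $\mathcal{C}$, beginning with $\Z\wr\Z$, contain $\Z^{d}$ for every $d$. Their free Cantor actions have infinite dynamic asymptotic dimension in the sense of \cite{GWY}, and are not such unions. Our substitute for finite dimension is a cover with two parts. The first part has a fixed dimension at a prescribed scale. The second has a dimension which depends on that scale, but keeps this dimension at a second scale which may be arbitrarily large. In coarse geometry, covers of this kind appear in the work of Yamauchi \cite{Y} and Dydak \cite{D}. We use them in a recursion modelled on that of \cite{GJ}. The number of boundaries passing through a point is now finite, but no longer has a uniform bound.

We do not settle the conjecture for all amenable groups, or even for all solvable groups. The argument needs the dimension of the first part of the cover to be independent of the scale, and it does not apply to $\Z\wr(\Z\wr\Z)$, for instance.

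Section 2 states the key technical result, Theorem \ref{thm:key}, and deduces Theorem \ref{thm:main} from it. Section 3 contains some colouring lemmas. In Section 4 we tile the orbits of finitely generated subgroups of $N$ so that the boundaries are scattered. Section 5 constructs the covers with two parts, and Section 6 uses them to prove Theorem \ref{thm:key}.

\section{Preliminaries}

Throughout, $G$ acts freely on a compact, metrizable, totally disconnected space $X$. A \emph{scale} is a finite symmetric subset of $G$ containing $e$. For a scale $S$, the \emph{$S$-components} of $U\subset X$ are the components of the graph on $U$ joining $x$ to $sx$ for $s\in S$. We say that $U$ is \emph{$S$-bounded} (by the scale $F$) if each $S$-component lies in $Fx$ for each of its points $x$. A \emph{local map} is a map $x\mapsto\gamma(x)x$ with $\gamma:X\to G$ continuous. A \emph{tiling} is a compact open subequivalence relation of $R_{\varphi}$ on $X$, and its classes are \emph{tiles}.

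Two standard facts will be used without comment. First, consider a loopless graph on a clopen set, whose edges form a compact open subset of $R_{\varphi}$ and whose degrees are at most $\Delta$. It has a clopen maximal independent set and a continuous proper colouring with $\Delta+1$ colours. (Split the vertices into finitely many clopen independent sets and proceed greedily.) Second, a compact open equivalence relation splits into finitely many clopen towers, and these can be refined so that any given finitely many continuous finite-valued functions are constant on their levels. Hence a finite choice which can be made in each class separately, subject to conditions expressed by such functions, can be made continuously. This applies to the $S$-components of an $S$-bounded clopen set. In particular, a tiling has a \emph{selector}: a local map sending each tile to one of its points.

We write $R[x]$ for the class of $x$, $R|Y$ for $R\cap(Y\times Y)$, and $R\vee R'$ for the equivalence relation generated by $R$ and $R'$. A closed set is \emph{$R$-thin} if it is null for all measures in $M(X,R)$, and \emph{$R$-sparse} if it meets each class at most once. For a minimal AF-relation on a Cantor set, a sparse set is thin and the restriction to it is trivial, hence \'etale. The following is therefore a special case of \cite[Lemma 4.15]{GPS2}; see also \cite{MR}.

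\begin{thm}\label{thm:extend}
Let $R$ be a minimal AF-relation on a Cantor set $X$. Any homeomorphism between two $R$-sparse sets extends to a homeomorphism $h$ of $X$ with $h\times h(R)=R$.
\end{thm}

We also need almost finiteness, in the form given in \cite[Theorem 10.2]{K}. It is due to Kerr and Naryshkin \cite{KN} for elementary amenable groups, which is all we use, and to Glasner and Liu \cite{GL} in general.

\begin{thm}\label{thm:af}
Let $G$ be infinite and amenable. For every scale $S$ and $\epsilon>0$ there is a tiling all of whose tiles $C$ satisfy $|\{x\in C\mid Sx\not\subset C\}|<\epsilon|C|$.
\end{thm}

The following result, which does not require minimality, is proved in Sections 3 to 6.

\begin{thm}\label{thm:key}
Let $G$ belong to $\mathcal{C}$. There are local maps $f_{n}$, $n\geq1$, such that for every $x\in X$ and $g\in G$ we have $f_{n}(gx)=f_{n}(x)$ for all but finitely many $n$.
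\end{thm}

To pass from this to Theorem \ref{thm:main} we need three lemmas. The first is a variant of Matui's splitting theorem \cite{M} in which the thin set need not be \'etale.

\begin{lemma}\label{lem:split}
Let $R$ be a minimal AF-relation on a Cantor set $X$ and let $Y$ be $R$-thin. There is a minimal AF-relation $R^{Y}\subset R$ such that $Y$ is $R^{Y}$-sparse, $R=R^{Y}\vee(R|Y)$ and $M(X,R^{Y})=M(X,R)$.
\end{lemma}

\begin{proof}
Write $R$ as an increasing union of compact open subrelations $R_{n}$, with $R_{0}$ the diagonal. Given $\epsilon>0$, compactness of $M(X,R)$ shows that every sufficiently small clopen neighbourhood $O$ of $Y$ has measure less than $\epsilon$ for all invariant measures. For large $n$, the proportion of each $R_{n}$-class lying in $O$ is then less than $\epsilon$, since limits of uniform measures on such classes are invariant.

So, after passing to a subsequence, there are clopen sets $X=Y_{0}\supset Y_{1}\supset\cdots$ with intersection $Y$ such that every $R_{n}$-class $C$, $n\geq1$, satisfies
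\[
|C\cap Y_{n}|\leq\frac{|C|}{b_{n}(nb_{n}+1)},
\]
where $b_{n}$ is the largest size of an $R_{n-1}$-class. Thus $C$ contains at least $nb_{n}|C\cap Y_{n}|$ classes of $R_{n-1}$ which miss $Y_{n}$.

Define $r_{n}:X\to X$ as follows. It fixes $Y_{n}$ pointwise. For $x\notin Y_{n}$, let $j\leq n$ be largest such that $R_{j}[x]$ misses $Y_{n}$. The map $r_{n}$ is constant on $R_{j}[x]$, with value in $R_{j+1}[x]\cap Y_{n}$ if $j<n$, and in $R_{n}[x]$ if $j=n$. We distribute the classes with $j=n-1$ so that each point of $Y_{n}$ receives at least $nb_{n}$ of them. All choices are made continuously. Put $\ell_{n}=r_{n}\circ\cdots\circ r_{1}$, with $\ell_{0}$ the identity. The fibres of $\ell_{n}$ are the classes of a compact open subrelation $R_{n}'\subset R_{n}$. These increase, and we let $R^{Y}$ be their union.

For $j\leq n$ and any $R_{j}$-class $C$, we claim that
\begin{enumerate}
\item[(i)] if $C$ meets $Y_{n}$, then $\ell_{n}(C)\subset C\cap Y_{n}$;
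\item[(ii)] otherwise, $\ell_{n}$ is constant on $C$.
\end{enumerate}
Both statements hold for $r_{n}$ by definition. We argue by induction on $n$, the case $n=0$ being trivial. If $j=n$ or $C$ meets $Y_{n-1}$, then $\ell_{n-1}(C)\subset C$ and the claim follows. In the remaining case, $C$ misses $Y_{n}$ and $\ell_{n-1}$ is already constant on it.

Each $\ell_{n}$ fixes $Y$, so $Y$ is $R^{Y}$-sparse. A finite set meets $Y_{n}$ and $Y$ in the same points when $n$ is large. Hence, if $R[x]$ meets $Y$, then (i) shows that $x$ is $R^{Y}$-equivalent to a point of $Y$. If $R[x]$ misses $Y$, then (ii) gives $R[x]=R^{Y}[x]$. Therefore $R=R^{Y}\vee(R|Y)$.

An $R_{n}'$-class is either a whole $R_{n}$-class, or consists of part of one $R_{n-1}$-class and at least $nb_{n}$ whole ones. Every non-empty open set meets all $R_{n-1}$-classes for large $n$, so $R^{Y}$ is minimal. Moreover, for $\mu\in M(X,R^{Y})$, the set of $x$ with $R_{n-1}[x]\not\subset R_{n}'[x]$ has measure at most $1/n$. So the $R$-invariant set $\{x\mid R[x]=R^{Y}[x]\}$ is conull, and $\mu$ is $R$-invariant.
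\end{proof}

\begin{lemma}\label{lem:sub}
Let $\varphi$ be a free minimal Cantor action of an amenable group. There are a minimal AF-relation $R\subset R_{\varphi}$ and an $R$-thin set $Y$ with $R_{\varphi}=R\vee(R_{\varphi}|Y)$.
\end{lemma}

\begin{proof}
Let the scales $S_{n}$ increase to $G$. We construct increasing tilings $R_{n}$ satisfying the conclusion of Theorem \ref{thm:af} for $(S_{n},1/n)$. Let $p$ be a selector for $R_{n-1}$, with $p(x)\in Fx$ for a scale $F$. Apply Theorem \ref{thm:af} to $(FS_{n}F,\epsilon)$, and replace each tile $C$ by $C'=p^{-1}(C)$. We have $|C'|\leq|FC|\leq(1+\epsilon|F|)|C|$, while $S_{n}x\subset C'$ whenever $FS_{n}x\subset C$. So, for small $\epsilon$, these sets form the required tiling.

Let $R=\bigcup R_{n}$. Each class contains, for every $n$, a set $S_{n}x$, so $R$ is minimal. The set $Y_{g}=\{x\mid(x,gx)\notin R\}$ is closed. It is $R$-thin, because it occupies less than $1/n$ of each $R_{n}$-class when $g\in S_{n}$. Note that $gY_{g}=Y_{g^{-1}}$.

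Enumerate $G=\{g_{1},g_{2},\dots\}$ and take clopen neighbourhoods $O_{k}$ shrinking to a point $x_{0}$. By minimality and compactness there are local maps $\psi_{k}:X\to O_{k}$ with graphs in $R$. The set $Y=\{x_{0}\}\cup\bigcup_{k}\psi_{k}(Y_{g_{k}})$ is closed and thin. It meets the $R$-classes of both members of any pair in $R_{\varphi}\setminus R$, as required.
\end{proof}

The coding in the next lemma is well known; compare \cite{GJ,SS,KJ}.

\begin{lemma}\label{lem:embed}
Suppose that $\varphi$ satisfies the conclusion of Theorem \ref{thm:key}, and let $R$ be a minimal AF-relation on a Cantor set $X'$. There is a continuous injection $\iota:X\to X'$ with $R$-thin image such that $(x,y)\in R_{\varphi}$ if and only if $(\iota x,\iota y)\in R$.
\end{lemma}

\begin{proof}
We may assume that $f_{1}$ is the identity. Write $f_{n}(x)=\gamma_{n}(x)x$, and let $\Gamma_{n}$ be the finite set of values of the functions $\gamma_{n}\gamma_{m}^{-1}$, $m\leq n$. Choose a finite clopen partition $\mathcal{P}_{n}$ such that $g^{-1}P$ has diameter less than $1/n$ for $P\in\mathcal{P}_{n}$ and $g\in\Gamma_{n}$. Let $\alpha_{n}(x)$ be the pair consisting of $\gamma_{n+1}(x)\gamma_{n}(x)^{-1}$ and the member of $\mathcal{P}_{n}$ containing $f_{n}(x)$. It ranges over a finite set $A_{n}$.

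If $(x,y)\in R_{\varphi}$, then $\alpha_{n}(x)=\alpha_{n}(y)$ for large $n$, by freeness. Conversely, suppose that this equality holds for all $n\geq m$. For each such $n$, a single $g\in\Gamma_{n}$ sends $f_{m}(x),f_{m}(y)$ to $f_{n}(x),f_{n}(y)$, which lie in one member of $\mathcal{P}_{n}$. Hence $f_{m}(x)=f_{m}(y)$. This gives $(x,y)\in R_{\varphi}$, and $x=y$ if $m=1$.

Represent $R$ as tail equivalence on a simple Bratteli diagram \cite{GPS2}. After telescoping, there are vertices $v_{n}$ at level $n$ with at least $2|A_{n}|$ edges from $v_{n-1}$ to $v_{n}$. Identify $A_{n}$ with a set of such edges and let $\iota(x)=(\alpha_{n}(x))_{n}$. The image uses at most a fraction $2^{-n}$ of the paths ending at $v_{n}$, so it is thin.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Theorem \ref{thm:key}]
Take $R$ and $Y$ from Lemma \ref{lem:sub}, and $\iota:X\to X$ from Lemma \ref{lem:embed} for this $R$. Put $Z=\iota(Y)$. Lemma \ref{lem:split} gives
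\[
R_{\varphi}=R^{Y}\vee(R_{\varphi}|Y),\qquad R=R^{Z}\vee(R|Z).
\]
The minimal AF-relations $R^{Y}$ and $R^{Z}$ have the same invariant measures. By Theorem \ref{thm:GPS}, some homeomorphism $h_{1}$ carries the first onto the second. Both $h_{1}(Y)$ and $Z$ are $R^{Z}$-sparse. By Theorem \ref{thm:extend}, there is a homeomorphism $h_{2}$ preserving $R^{Z}$ such that $h=h_{2}h_{1}$ agrees with $\iota$ on $Y$. Then $h$ carries $R^{Y}$ onto $R^{Z}$ and $R_{\varphi}|Y$ onto $R|Z$. So $h\times h(R_{\varphi})=R$.
\end{proof}

\section{Colourings}

From now on, $N$ is a normal subgroup of $G$ which is nilpotent of class at most $c$, where $c\geq1$. For a scale $B\subset N$, put $\Delta(B)=100^{c^{2}|B|^{c}}$. Call an integer $\rho\geq1$ \emph{good} for $B$ if $|B^{10\rho}|\leq\Delta(B)|B^{\rho}|$.

\begin{lemma}\label{lem:growth}
For every $r\geq1$, we have $|B^{r}|\leq(r+1)^{c^{2}|B|^{c}}$, and there is a good $\rho$ with $r\leq\rho\leq r(r+1)$.
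\end{lemma}

\begin{proof}
The Magnus map $x_{i}\mapsto1+X_{i}$ embeds the free nilpotent group of class $c$ and rank $|B|$ in the non-commutative integer polynomials truncated above degree $c$ \cite[Chapter 5]{MKS}. For a positive word of length $r$, each of the $|B|^{j}$ coefficients in degree $j$ lies between $0$ and $r^{j}$. This gives the first statement.

Let $J$ be least with $10^{J}\geq r+1$. Then $|B^{10^{J}r}|\leq\Delta(B)^{J}$, so one of the numbers $10^{i}r$ with $0\leq i<J$ is good.
\end{proof}

A \emph{$(B,\rho)$-net} is a clopen set $Y$ such that the sets $B^{\rho}y$, $y\in Y$, are pairwise disjoint and $B^{2\rho}Y=X$. Nets exist, as maximal independent sets. Each has a \emph{projection}, meaning a local map $p:X\to Y$ with $p(x)\in B^{2\rho}x$. If $\rho$ is good, counting gives
\begin{equation}\label{eq:net}
|Y\cap B^{9\rho}x|\leq\Delta(B)\qquad(x\in X).
\end{equation}

\begin{lemma}\label{lem:nilcover}
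For every $r\geq1$, the space $X$ is a union of $\Delta(B)$ clopen $B^{r}$-bounded sets.
\end{lemma}

\begin{proof}
Take a good $\rho\geq r$ and a net $Y$ with projection $p$. By (\ref{eq:net}), we can colour $Y$ with $\Delta(B)$ colours so that distinct points $y$ and $y'\in B^{5\rho}y$ have different colours. Give $x$ the colour of $p(x)$. Then $p$ is constant on the $B^{r}$-components of each colour class.
\end{proof}

The next two lemmas use the colour reduction of Cole and Vishkin \cite{CV}. The point of the first is that the number of colours does not depend on $r$.

\begin{lemma}\label{lem:colour}
There is a constant $C_{0}$, depending only on $c$, with the following property. Let $B\subset N$ be a scale, $t\in G\setminus\langle B\rangle$ and $r\geq1$. Then $X$ has a continuous colouring $\kappa$ with at most $2^{2^{C_{0}|B|^{c}}}$ colours such that $\kappa(y)\neq\kappa(x)$ whenever $y\in B^{r}tB^{r}x$.
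\end{lemma}

\begin{proof}
There is a subgroup $N_{t}\leq N$ which contains $B$, is normalized by $t$, and does not contain $t$. Indeed, if $t\notin N$ we take $N$. Otherwise we take $\langle B\rangle Z_{i}$, where $(Z_{i})$ is the upper central series of $N$ and $i$ is largest with $t\notin\langle B\rangle Z_{i}$.

For $j\geq1$, let $B_{j}=\bigcup_{i=0}^{j}t^{i}Bt^{-i}\subset N_{t}$ and $\Delta_{j}=\Delta(B_{j})$. Put $r_{1}=2r$. Given $r_{j}$, choose $\rho_{j}$ good for $B_{j}$ with $r_{j}\leq\rho_{j}\leq r_{j}(r_{j}+1)$, and put $r_{j+1}=5\rho_{j}$. Let $l_{j}\geq1$ be least such that there is a continuous $\kappa_{j}:X\to\{0,1\}^{l_{j}}$ with
\[
\kappa_{j}(y)\neq\kappa_{j}(x)\quad\text{whenever }y\in B_{j}^{r_{j}}tx.
\]
Since $B^{r}tB^{r}\subset B_{1}^{r_{1}}t$, it suffices to bound $l_{1}$. As $e\notin N_{t}t$, such a colouring exists with $2|B_{j}^{r_{j}}|+1$ colours. Also $r_{j+1}+1\leq(r_{j}+1)^{4}$. So, by Lemma \ref{lem:growth}, the numbers $a_{j}=\log_{2}l_{j}$ satisfy $a_{j}=O(j)$ as $j\to\infty$.

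Let $p$ be the projection to a $(B_{j},\rho_{j})$-net and put $\kappa'=\kappa_{j+1}\circ p$. If $y\in B_{j}^{r_{j}}tx$, then
\[
p(y)\in B_{j}^{3\rho_{j}}tx\subset B_{j}^{3\rho_{j}}tB_{j}^{2\rho_{j}}p(x)\subset B_{j+1}^{r_{j+1}}t\,p(x).
\]
So, for fixed $x$, the words $\kappa'(y)$ all differ from $\kappa'(x)$, and by (\ref{eq:net}) there are at most $\Delta_{j}$ of them. For each one, choose a position at which it differs from $\kappa'(x)$, and record this position together with the bit of $\kappa'(x)$ there. Repeating entries if necessary, we obtain a list of $\Delta_{j}$ pairs, which we take as the new colour of $x$. The list of $y$ contains only pairs consistent with $\kappa'(y)$, so it differs from the list of $x$.

It follows that $l_{j}\leq\Delta_{j}(2+a_{j+1})$, and hence $a_{j}\leq\log_{2}\Delta_{j}+2+a_{j+1}/2$. Iterating, and using $2^{-j}a_{j}\to0$ and $|B_{j}|\leq(j+1)|B|$, we get
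\[
a_{1}\leq\sum_{j\geq1}2^{1-j}\bigl(2+7c^{2}(j+1)^{c}|B|^{c}\bigr)\leq C_{0}|B|^{c}.\qedhere
\]
\end{proof}

\begin{defn}
For a countable group $Q$, let $D(Q)$ be the least $D$, possibly infinite, with the following property. For every scale $S\subset Q$, every compact, metrizable, totally disconnected free $Q$-space is a union of $D$ clopen $S$-bounded sets.
\end{defn}

Thus $D(Q)-1$ is the supremum of the dynamic asymptotic dimensions of these actions. We will need such covers to be given by a local rule. This is an instance of the correspondence between continuous colourings and distributed algorithms studied by Bernshteyn \cite{B}.

\begin{lemma}\label{lem:rule}
Suppose that $D=D(Q)<\infty$ and let $S$ be a scale in $Q$. There is a scale $E\supset S$ such that the following holds for all large $m$. Put $K=2^{2^{2^{m^{2}}}}$, and let $Q$ act on the set $\Gamma$ of maps $\gamma:(E\setminus\{e\})\times Q\to\{1,\dots,K\}$ by $(v\gamma)(q,u)=\gamma(q,uv)$. Then there is $\Lambda:\Gamma\to\{1,\dots,D\}$ with these properties.
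\begin{enumerate}
\item $\Lambda(\gamma)$ depends only on the values $\gamma(q,u)$ with $u\in E^{m}$.
\item Suppose that $\gamma(q,qu)\neq\gamma(q,u)$ for all $q\in E\setminus\{e\}$ and $u\in E^{m}$. If $v_{0}=e$, $v_{j}\in Sv_{j-1}$ and $\Lambda(v_{j}\gamma)=\Lambda(\gamma)$ for $1\leq j\leq n$, then $v_{n}\in E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q$ act on $\Omega^{+}=\{1,\dots,6\}^{(Q\setminus\{e\})\times Q}$ by the same formula. Let $\Omega$ be the closed invariant set defined by $\omega(q,qu)\neq\omega(q,u)$ for all $q,u$. The action on $\Omega$ is free. So there is a continuous $\lambda:\Omega^{+}\to\{1,\dots,D\}$ whose level sets in $\Omega$ are $S$-bounded, by $F$ say.

Let $O$ be the set of $\omega\in\Omega^{+}$ such that every $S$-path in $Q$ starting at $e$, along which $v\mapsto\lambda(v\omega)$ is constant, stays in $F$. This condition involves only $v\in SF$, so $O$ is a clopen neighbourhood of $\Omega$. By compactness, there is a scale $E\supset S\cup F$ such that $\lambda$ depends only on coordinates with $q,u\in E$, and the defining inequalities of $\Omega$ with $q,u\in E$ already imply $\omega\in O$.

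Number $k$ colours by binary words of length $\lceil\log_{2}k\rceil$. To a pair $(a,b)$ of distinct colours, assign the first position where they differ and the bit of $a$ there. Then $(a,b)$ and $(b,b')$ receive different values, and there are $2\lceil\log_{2}k\rceil$ possible values. Starting from $K$ colours and repeating this $i$ times, where $i=O(\log m)$, we obtain $\psi:\{1,\dots,K\}^{i+1}\to\{1,\dots,6\}$ such that
\[
\psi(a_{0},\dots,a_{i})\neq\psi(a_{1},\dots,a_{i+1})
\]
whenever consecutive terms of $a_{0},\dots,a_{i+1}$ are distinct. For large $m$, we have $i<m$. Put
\[
\omega_{\gamma}(q,u)=\psi\bigl(\gamma(q,u),\gamma(q,qu),\dots,\gamma(q,q^{i}u)\bigr)
\]
for $q\in E\setminus\{e\}$, and $\omega_{\gamma}(q,u)=1$ for the other $q$. The map $\gamma\mapsto\omega_{\gamma}$ is equivariant, and the hypothesis in part 2 gives $\omega_{\gamma}\in O$. So $\Lambda(\gamma)=\lambda(\omega_{\gamma})$ has both properties.
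\end{proof}

\section{Tilings with scattered boundaries}

In this section, we tile the orbits of a finitely generated subgroup of $N$. We want the boundaries to have bounded dimension at an arbitrarily large scale of the whole group $G$. We cut along spheres of random radii, as in the ball carving method; compare \cite{BY}. The local lemma is applied only to finite sets, in a bounded number of rounds, and a weight function keeps the earlier rounds from obstructing the later ones.

\begin{prop}\label{prop:scatter}
Let $B\subset N$ be a scale and let $h\geq1$ be an integer with $|B^{r}|=O(r^{h})$. For every scale $T\subset G$ there is a tiling $P$, whose tiles lie in $\langle B\rangle$-orbits, with the following property. If
\[
\partial P=\{x\mid Bx\not\subset P[x]\},
\]
then $T\,\partial P$ is a union of $2h$ clopen $T$-bounded sets.
\end{prop}

\begin{proof}
We may assume that $B\subset T$. Put $d=2h$ and $L=T^{d+2}$. Let $r$ be a large integer which is good for $B$, and let $Y$ be a $(B,r)$-net. For $y\in Y$ and $2r<\theta\leq3r$, define the \emph{sphere} and the \emph{region}
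\[
W_{y}(\theta)=(B^{\theta}\setminus B^{\theta-1})y,\qquad C_{y}=LB^{3r}y.
\]
The main task is to find a continuous function $\theta(y)$ such that
\begin{equation}\label{eq:mult}
\text{each point lies in }LW_{y}(\theta(y))\text{ for at most $d$ values of }y.
\end{equation}

Let $S_{r}=B^{3r}L^{2}B^{6r}L^{2}B^{3r}$. If $C_{y}$ and $C_{y'}$ meet a common region, then $y'\in S_{r}y$. We first partition $Y$ into clopen sets $Y_{1},\dots,Y_{k}$, with $k$ independent of $r$, such that
\begin{enumerate}
\item[(i)] distinct points of $Y_{i}$ have disjoint regions;
\item[(ii)] $Y_{i}$ is $S_{r}$-bounded.
\end{enumerate}

If $C_{y}$ meets $C_{y'}$, then $y'\in B^{3r}tB^{3r}y$ for some $t\in L^{2}$. For each $t\in L^{2}\setminus\langle B\rangle$, Lemma \ref{lem:colour} separates these pairs. If $t\in L^{2}\cap\langle B\rangle$ and $r$ is large, then $y'\in B^{7r}y$, so by (\ref{eq:net}) the distinct pairs can be separated with $\Delta(B)$ colours. This takes care of (i).

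For (ii), let $B_{1}=(L^{4}\cap N)\cup\bigcup_{g\in L^{4}}gBg^{-1}$, so that $S_{r}\subset B_{1}^{12r}L^{4}$. For each $t\in L^{4}\setminus N$, Lemma \ref{lem:colour} separates $y$ from $B_{1}^{12r}ty$. The remaining steps belong to $B_{1}^{13r}$, and Lemma \ref{lem:nilcover} makes their components bounded. The common refinement of all these colourings is the required partition.

We now choose $\theta$ on $Y_{1},\dots,Y_{k}$ in turn. At any stage, let $\nu(x)$ be the number of $y$ already treated with $x\in LW_{y}(\theta(y))$. Give $x$ the weight $w(x)=r^{\nu(x)/2}$, and write $w(C)$ for the total weight of a finite set. We will ensure that after $i$ rounds
\begin{equation}\label{eq:weight}
w(C_{z})\leq2^{i}|L||B^{3r}|\qquad\text{for all }z\in Y.
\end{equation}
This is clear for $i=0$. Suppose that it holds for some $i<k$. Call its right-hand side $\beta$, and put $\epsilon=2|L|/\sqrt{r}$.

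Let $y\in Y_{i+1}$. A point lies in $LW_{y}(\theta)$ for at most $|L|$ of the $r$ values of $\theta$. Hence at least $r/2$ values satisfy $w(LW_{y}(\theta))\leq2|L|\beta/r$. Choose $\theta(y)$ uniformly among these, independently for different $y$. By (i), the increase in $w(C_{z})$ during this round is at most $\sum_{y}\xi_{y}$, where
\[
\xi_{y}=\sqrt{r}\;w\bigl(C_{z}\cap LW_{y}(\theta(y))\bigr).
\]
These variables are independent and satisfy $0\leq\xi_{y}\leq\epsilon\beta$. By (i) again, each point is hit with probability at most $2|L|/r$, so $\sum_{y}\mathbb{E}\xi_{y}\leq\epsilon\beta$. Since $\exp(s)\leq1+2s$ on $[0,1]$, the expectation of $\exp(\sum_{y}\xi_{y}/(\epsilon\beta))$ is at most $\exp(2)$. Therefore the bad event $\sum_{y}\xi_{y}>\beta$ has probability at most $\exp(2-1/\epsilon)$.

The bad event for $z$ involves only those $y$ whose regions meet $C_{z}$. These lie in a single $S_{r}$-component of $Y_{i+1}$. It shares variables with at most $|S_{r}|$ other bad events. Now $|S_{r}|$ grows polynomially in $r$, while $1/\epsilon$ grows like $\sqrt{r}$. So, for large $r$, the Lov\'asz local lemma \cite{EL} gives a choice on each finite component which avoids all its bad events. By (ii), these choices can be made continuously. This establishes (\ref{eq:weight}) for $i+1$.

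The regions cover $X$, so at the end $r^{\nu(x)/2}\leq2^{k}|L||B^{3r}|=O(r^{h})$ for all $x$. For large $r$, this gives (\ref{eq:mult}).

Write $W_{y}=W_{y}(\theta(y))$. The balls $B^{\theta(y)}y$ cover $X$. Let two points be $P$-equivalent if they belong to exactly the same balls. This is a tiling with tiles in $\langle B\rangle$-orbits, and $\partial P\subset\bigcup_{y}BW_{y}$. For $x\in T\,\partial P$, the sets
\[
I_{j}(x)=\{y\in Y\mid x\in T^{j+1}W_{y}\},\qquad1\leq j\leq d+1,
\]
are non-empty, increasing and of size at most $d$. So $T\,\partial P$ is the union of the clopen sets $V_{j}=\{x\in T\,\partial P\mid I_{j}(x)=I_{j+1}(x)\}$, $1\leq j\leq d$. If $x$ and $x'\in Tx$ both lie in $V_{j}$, then $I_{j}(x)\subset I_{j+1}(x')=I_{j}(x')$, and symmetrically. Hence each $T$-component of $V_{j}$ lies in a single region, and $V_{j}$ is $T$-bounded.
\end{proof}

\section{Covers at two scales}

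Away from the boundaries of a tiling as above, the quotient $G/N$ behaves locally as if it acted on the tiles. This allows us to lift covers from the quotient. We must keep track of the directions in which their components are large.

Call a subset of $G$ \emph{flat} if it is contained in $\Phi A$ for a finite set $\Phi\subset G$ and a finitely generated subgroup $A\leq N$. Since $N$ is normal, finite unions, products and inverses of flat sets are flat.

\begin{thm}\label{thm:cover}
Suppose that $D=D(G/N)<\infty$, and let $\Sigma$ be flat. There are an integer $d$ and a symmetric flat set $\Sigma'$ such that, for all scales $S\subset\Sigma$ and $T\subset G$, there is a clopen cover
\[
X=U_{1}\cup\dots\cup U_{D}\cup V_{1}\cup\dots\cup V_{d}
\]
in which the $U_{i}$ are $S$-bounded by a scale $F\subset\Sigma'$ and the $V_{j}$ are $T$-bounded.

If $h\geq1$ is an integer such that $|B^{r}|=O(r^{h})$ for each scale $B\subset N$, then we may take $d=2h$.
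\end{thm}

\begin{proof}
Write $g\mapsto\bar{g}$ for the quotient map onto $Q=G/N$, and fix a section $u\mapsto\tilde{u}$ with $\tilde{e}=e$. Let $\Sigma\subset\Phi A_{0}$, where $\Phi$ is a scale and $A_{0}\leq N$ is finitely generated. Let $E$ be given by Lemma \ref{lem:rule} for the scale $\bar{\Phi}$. For $m\geq1$, consider the following elements of $N$:
\begin{equation}\label{eq:elements}
\begin{aligned}
&\tilde{u}\,s\,(\widetilde{u\bar{s}})^{-1}&&(u\in E^{m+3},\ s\in\Phi A_{0}),\\
&\widetilde{qu}\,\tilde{u}^{-1}\tilde{q}^{-1}&&(u\in E^{m},\ q\in E).
\end{aligned}
\end{equation}
They lie in a subgroup $A\leq N$ generated by a scale $B$ of size $O(|E|^{m})$. Indeed, it suffices to use the elements in (\ref{eq:elements}) with $s\in\Phi$, together with the conjugates of the generators of $A_{0}$ by the $\tilde{u}$, $u\in E^{m+4}$.

Fix $m$ so large that Lemma \ref{lem:rule} applies and $C_{0}|B|^{c}\leq2^{m^{2}}$. Choose $h\geq1$ with $|B^{r}|=O(r^{h})$, and put
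\[
d=2h,\qquad\Sigma'=A\tilde{E}\cup(A\tilde{E})^{-1}.
\]

Now let $S$ and $T$ be given. The elements (\ref{eq:elements}) with $s\in S$ lie in $B^{r_{0}}$ for some $r_{0}$. Let $T_{1}$ be a scale containing $T$ and all the sets $\tilde{u}^{-1}B^{r_{0}}$, $u\in E^{m+4}$. Let $P$ be given by Proposition \ref{prop:scatter} for $B$ and $T_{1}$, and let $p$ be a selector for $P$. The set $V=T_{1}\partial P$ is a union of $d$ clopen $T$-bounded sets $V_{j}$.

If $x\notin V$ and $u\in E^{m+4}$, then $B^{r_{0}}\tilde{u}x$ misses $\partial P$, and so lies in one tile. It follows that
\begin{equation}\label{eq:equiv}
p(\tilde{u}sx)=p(\widetilde{u\bar{s}}\,x)\qquad(x\notin V,\ s\in S,\ u\in E^{m+3}).
\end{equation}

Choose $r\geq r_{0}$ with $p(x)\in B^{r}x$ for all $x$. For $q\in E\setminus\{e\}$, Lemma \ref{lem:colour} gives a continuous $\kappa_{q}:X\to\{1,\dots,K\}$ separating each $x$ from $B^{2r}\tilde{q}B^{2r}x$, where $K$ is as in Lemma \ref{lem:rule}. Define $\gamma_{x}(q,u)=\kappa_{q}(p(\tilde{u}x))$. For $u\in E^{m}$ we have $p(\widetilde{qu}\,x)\in B^{2r}\tilde{q}B^{r}p(\tilde{u}x)$. So every $\gamma_{x}$ satisfies the hypothesis in part 2 of Lemma \ref{lem:rule}. Put
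\[
U_{i}=\{x\in X\setminus V\mid\Lambda(\gamma_{x})=i\},\qquad1\leq i\leq D.
\]
These sets are clopen and cover $X\setminus V$.

Let $x_{0},\dots,x_{n}$ be a path in $U_{i}$, with $x_{j}=s_{j}x_{j-1}$ and $s_{j}\in S$. Put $v_{0}=e$ and $v_{j}=\bar{s}_{j}\cdots\bar{s}_{1}$. We prove by induction on $n$ that
\begin{equation}\label{eq:path}
v_{n}\in E\qquad\text{and}\qquad p(\tilde{u}x_{n})=p(\widetilde{uv_{n}}\,x_{0})\quad(u\in E^{m}).
\end{equation}
Assume this for all shorter paths. Then $v_{n}\in E^{2}$, and $uv_{n}v_{j}^{-1}\in E^{m+3}$ for $u\in E^{m}$ and $j\leq n$. Applying (\ref{eq:equiv}) to $x_{j-1}$, $s_{j}$ and $uv_{n}v_{j}^{-1}$, for $j=n,\dots,1$, gives the second assertion. Consequently $\Lambda(v_{j}\gamma_{x_{0}})=\Lambda(\gamma_{x_{j}})=i$ for all $j\leq n$, and Lemma \ref{lem:rule} gives $v_{n}\in E$.

Taking $u=e$ in (\ref{eq:path}), we get $x_{n}\in B^{2r}\tilde{E}x_{0}$. So $U_{i}$ is $S$-bounded by $F=B^{2r}\tilde{E}\cup(B^{2r}\tilde{E})^{-1}\subset\Sigma'$.
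\end{proof}

For polycyclic groups, and a number of others, the following consequence is contained in \cite{CJMST}.

\begin{cor}\label{cor:hirsch}
If $Q$ is countable and virtually solvable of finite Hirsch length, then $D(Q)<\infty$.
\end{cor}

\begin{proof}
We use induction on the derived length of a solvable normal subgroup of finite index. If $Q$ is finite, then $D(Q)=1$. Otherwise, let $N$ be the last non-trivial term of the derived series of that subgroup. It is abelian and normal in $Q$, with torsion-free rank at most some $h\geq1$. Theorem \ref{thm:cover} with $\Sigma=S=T$ gives $D(Q)\leq D(Q/N)+2h$.
\end{proof}

\section{Local maps and boundaries}

We now prove Theorem \ref{thm:key}. Let $G\in\mathcal{C}$, with $N$ as in the definition. By Corollary \ref{cor:hirsch}, $D=D(G/N)$ is finite.

Finiteness will be measured as follows. A finite set $J\subset\N=\{1,2,\dots\}$ is a \emph{Schreier set} if it is empty or $|J|\leq\min J$. Subsets of Schreier sets are Schreier sets. Any $J\subset\N$ is divided into successive Schreier sets, which we call its \emph{pieces}. The first piece consists of the first $\min J$ elements of $J$ (or all of $J$ if there are fewer), and the others are obtained by repeating this on what is left. The number of the piece containing $n$ depends only on $J\cap[1,n]$.

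\begin{lemma}\label{lem:schreier}
A union of $b$ Schreier sets has at most $b$ pieces. Consequently, if every finite initial segment of $J$ is a union of $b$ Schreier sets, then $J$ is finite.
\end{lemma}

\begin{proof}
We may assume that the $b$ sets are non-empty, with minima $m_{1}\leq\dots\leq m_{b}$. Suppose that their union $J$ has more than $b$ pieces, with minima $p_{1}<p_{2}<\cdots$. At most $m_{1}+\dots+m_{i-1}$ elements of $J$ lie below $m_{i}$, and exactly $p_{1}+\dots+p_{i-1}$ lie below $p_{i}$. By induction, $m_{i}\leq p_{i}$ for $i\leq b$. Then $|J|\leq m_{1}+\dots+m_{b}\leq p_{1}+\dots+p_{b}<|J|$, which is absurd. The second statement follows because an infinite set has infinitely many pieces.
\end{proof}

\begin{defn}
A \emph{system} is a family $(f_{n},Z_{n})_{n\in I}$ of local maps $f_{n}$ and clopen sets $Z_{n}$, indexed by a finite set $I\subset\N$. For scales $S,L$ and an integer $d$, it has \emph{type} $(S,L,d)$ if, for every $x\in X$,
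\begin{enumerate}
\item the set
\[
J_{S}(x)=\{n\in I\mid f_{n}\text{ is not constant on }Sx,\text{ and }x\notin Z_{n}\}
\]
is a union of $D+1$ Schreier sets;
\item $Lx$ meets $Z_{n}$ for at most $d$ values of $n$.
\end{enumerate}
\end{defn}

Both conditions persist if $S$ and $L$ are made smaller. The next lemma lowers the third parameter without increasing the number of Schreier sets.

\begin{lemma}\label{lem:step}
Let $S\subset L$ be scales and $M\geq1$. Suppose that $X$ is covered by clopen sets $U_{1},\dots,U_{D}$, which are $S^{4D+6}$-bounded by $F$, and $V_{1},\dots,V_{d}$, which are $L^{8M+4}$-bounded by $F'$. Put $S'=S^{2D+3}FS^{2D+3}$.

There is a procedure which turns each system $(f_{n},Z_{n})_{n\in I}$ of type $(S',F',M)$, with all indices at least $M$, into a system $(f_{n}\circ\tau_{n},Z_{n}')_{n\in I}$ of type $(S,L,d)$. The local map $\tau_{n}$ and the set $Z_{n}'$ depend only on the terms with index at most $n$. Moreover, $\tau_{n}(x)\in S'F'L^{4M}x$ for all $x$.
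\end{lemma}

\begin{proof}
Call the $S^{4D+6}$-components of $U_{i}$ the \emph{$U$-cells} of colour $i$, and the $L^{8M+4}$-components of $V_{j}$ the \emph{$V$-cells} of colour $j$. Choose a point $z_{C}$ in each cell $C$, continuously and independently of the system.

For a $U$-cell $C$, the set $J_{S'}(z_{C})$ has at most $D+1$ pieces, by Lemma \ref{lem:schreier}. If $n$ lies in its $a$-th piece, we call $S^{2a}C$ a \emph{$U$-patch for $n$}. A $V$-cell $C$ lies in $F'z_{C}$, so it meets $Z_{n}$ for at most $M$ values of $n$. If $n$ is the $a$-th of these, we call $L^{4a}C$ a \emph{$V$-patch for $n$}. For a given $n$, patches of the same kind and colour are disjoint.

Let $\sigma_{n}(x)=z_{C}$, where $C$ is the cell of least colour whose $U$-patch for $n$ contains $x$. If there is no such cell, let $\sigma_{n}(x)=x$. Define $\pi_{n}$ in the same way from the $V$-patches, and put $\tau_{n}=\sigma_{n}\circ\pi_{n}$. Say that a patch \emph{splits} a set if it contains some but not all of its points. Put
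\[
Z_{n}'=\{x\mid\text{some $V$-patch for $n$ splits }Sx\}.
\]
These are local maps and clopen sets, with the stated dependence and displacement.

We check condition 2. If $Lx$ meets $Z_{n}'$, then a $V$-patch $L^{4a}C$ for $n$ splits $L^{2}x$. In each colour, only one cell $C$ has $L^{4M}C$ meeting $L^{2}x$. For this cell only one $a$ is possible, because $L^{2}x\subset L^{4a+4}C$ as soon as $L^{2}x$ meets $L^{4a}C$. Since $C$ and $a$ determine $n$, there are at most $d$ such $n$.

For condition 1, fix $x$. Let $J'$ be the set of $n$ such that $x\notin Z_{n}'$ and $f_{n}\tau_{n}$ is not constant on $Sx$. Let $n\in J'$. No $V$-patch for $n$ splits $Sx$, and if one contained $Sx$, then $\pi_{n}$ would be constant there. So all $V$-patches for $n$ miss $Sx$, and $f_{n}\sigma_{n}$ is not constant on $Sx$. Since $\sigma_{n}(Sx)\subset S'x$, the map $f_{n}$ is not constant on $S'x$.

Suppose first that $x$ lies in a $V$-cell. For $n\in J'$, this cell has no patch for $n$, so $x\notin Z_{n}$. Hence $J'\subset J_{S'}(x)$, and we are done.

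Otherwise, $x$ lies in a $U$-cell $C$. Consider the $n\in J'$ for which some $U$-patch splits $Sx$. As above, each colour has at most one pair $(C',a)$, with $a\leq D+1$, such that $S^{2a}C'$ splits $Sx$. So these $n$ are covered by $D$ Schreier sets. For any other $n\in J'$, all $U$-patches for $n$ miss $Sx$, since $\sigma_{n}$ is not constant there. Then $n\notin J_{S'}(z_{C})$, although $f_{n}$ is not constant on $Sx\subset S'z_{C}$. This forces $z_{C}\in Z_{n}$. There are at most $M$ such $n$, each at least $M$, so they form one further Schreier set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:key}]
The order of the choices matters. We fix all the dimensions first, using flat sets, and only afterwards the finite scales.

Let the scales $E_{k}$ increase to $G$, and put $\Sigma_{1}=E_{1}$. Given the symmetric flat set $\Sigma_{k}$, apply Theorem \ref{thm:cover} to $\Sigma_{k}^{4D+6}$ to obtain $d_{k}$ and $\Sigma_{k}'$. Put
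\[
\Sigma_{k+1}=E_{k+1}\cup\Sigma_{k}^{2D+3}\Sigma_{k}'\Sigma_{k}^{2D+3}.
\]
When this has been done for all $k$, let $M_{k}=d_{k+1}+1$, and choose integers $n_{1}<n_{2}<\cdots$ with $n_{k}\geq M_{k}$.

Next we construct scales $S_{k}\subset\Sigma_{k}$ and $L_{k}$ with $S_{k}\subset L_{k}\subset\langle S_{k}\rangle$, beginning with $S_{1}=L_{1}=E_{1}$. Given $S_{k}$ and $L_{k}$, Theorem \ref{thm:cover} provides a cover as in Lemma \ref{lem:step} for $S_{k},L_{k},M_{k}$ and $d_{k}$, with bounds $F_{k}\subset\Sigma_{k}'$ and $F_{k}'$. The $V$-cells lie in $\langle L_{k}\rangle$-orbits, so we may take $F_{k}'\subset\langle S_{k}\rangle$. Put
\[
S_{k+1}=E_{k+1}\cup S_{k}^{2D+3}F_{k}S_{k}^{2D+3},\qquad L_{k+1}=S_{k+1}\cup F_{k}'.
\]

Fix $m\geq1$. For $k=m+1,m,\dots,1$, we define a system $\mathbf{A}_{k}^{m}$ of type $(S_{k},L_{k},d_{k})$, indexed by $\{n_{k},\dots,n_{m}\}$. The system $\mathbf{A}_{m+1}^{m}$ is empty. Given $\mathbf{A}_{k+1}^{m}$, adjoin the term $(\mathrm{id},X)$ with index $n_{k}$. The result has type $(S_{k+1},L_{k+1},M_{k})$, and its indices are at least $M_{k}$. Apply Lemma \ref{lem:step}, with the $k$-th cover, to obtain $\mathbf{A}_{k}^{m}$.

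No term of the output of that lemma depends on later terms of the input. So $\mathbf{A}_{k}^{m}$ is an initial segment of $\mathbf{A}_{k}^{m+1}$. Letting $m\to\infty$, we obtain for each $k$ a sequence $(f_{n}^{k},Z_{n}^{k})$ indexed by $n\in\{n_{k},n_{k+1},\dots\}$, all of whose finite initial segments have type $(S_{k},L_{k},d_{k})$. A point $x$ lies in at most $d_{k}$ of the sets $Z_{n}^{k}$. Together with Lemma \ref{lem:schreier}, this shows that $f_{n}^{k}$ is constant on $S_{k}x$ for all but finitely many $n$. By joining points with finite paths, we see that the same holds on any finite subset of an $\langle S_{k}\rangle$-orbit.

The sequence $(f_{n}^{1})$ has the required property. Given $x$ and $g$, choose $k$ with $g\in S_{k}$. For indices $n\geq n_{k}$, the map $f_{n}^{1}$ is $f_{n}^{k}$ composed with $k-1$ maps from Lemma \ref{lem:step}. So there is a finite set $H\subset\langle S_{k}\rangle$, independent of $n$, such that $f_{n}^{1}(y)\in f_{n}^{k}(Hy)$ for all $y$. For large $n$, the map $f_{n}^{k}$ is constant on $Hx\cup Hgx$, and therefore $f_{n}^{1}(gx)=f_{n}^{1}(x)$.
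\end{proof}

This also completes the proof of Theorem \ref{thm:main}.

\begin{thebibliography}{99}

\bibitem{B} A. Bernshteyn, \emph{Probabilistic constructions in continuous combinatorics and a bridge to distributed algorithms}, Adv. Math. 415 (2023).

\bibitem{BY} A. Bernshteyn and J. Yu, \emph{Large-scale geometry of Borel graphs of polynomial growth}, arXiv:2302.04727.

\bibitem{CV} R. Cole and U. Vishkin, \emph{Deterministic coin tossing with applications to optimal parallel list ranking}, Inform. and Control 70 (1986).

\bibitem{CJMST} C. Conley, S. Jackson, A. Marks, B. Seward and R. Tucker-Drob, \emph{Borel asymptotic dimension and hyperfinite equivalence relations}, Duke Math. J. 172 (2023).

\bibitem{D} J. Dydak, \emph{Matrix algebra of sets and variants of decomposition complexity}, Rev. Mat. Complut. 33 (2020).

\bibitem{EL} P. Erd\H{o}s and L. Lov\'asz, \emph{Problems and results on 3-chromatic hypergraphs and some related questions}, in: Infinite and Finite Sets, North-Holland, 1975.

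\bibitem{GJ} S. Gao and S. Jackson, \emph{Countable abelian group actions and hyperfinite equivalence relations}, Invent. Math. 201 (2015).

\bibitem{GMPS1} T. Giordano, H. Matui, I. F. Putnam and C. F. Skau, \emph{Orbit equivalence for Cantor minimal $\Z^{2}$-systems}, J. Amer. Math. Soc. 21 (2008).

\bibitem{GMPS2} T. Giordano, H. Matui, I. F. Putnam and C. F. Skau, \emph{Orbit equivalence for Cantor minimal $\Z^{d}$-systems}, Invent. Math. 179 (2010).

\bibitem{GPS1} T. Giordano, I. F. Putnam and C. F. Skau, \emph{Topological orbit equivalence and $C^{*}$-crossed products}, J. Reine Angew. Math. 469 (1995).

\bibitem{GPS2} T. Giordano, I. F. Putnam and C. F. Skau, \emph{Affable equivalence relations and orbit structure of Cantor dynamical systems}, Ergodic Theory Dynam. Systems 24 (2004).

\bibitem{GL} E. Glasner and C. Liu, \emph{Comparison and almost finiteness for actions of amenable groups}, arXiv:2609.23702.

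\bibitem{GWY} E. Guentner, R. Willett and G. Yu, \emph{Dynamic asymptotic dimension: relation to dynamics, topology, coarse geometry, and $C^{*}$-algebras}, Math. Ann. 367 (2017).

\bibitem{KJ} H. M. Kang and S. Jackson, \emph{Continuous hyperfiniteness}, arXiv:2612.23502.

\bibitem{K} D. Kerr, \emph{Dimension, comparison, and almost finiteness}, J. Eur. Math. Soc. 22 (2020).

\bibitem{KN} D. Kerr and P. Naryshkin, \emph{Elementary amenability and almost finiteness}, arXiv:2107.05273.

\bibitem{MKS} W. Magnus, A. Karrass and D. Solitar, \emph{Combinatorial Group Theory}, Interscience, 1966.

\bibitem{M} H. Matui, \emph{An absorption theorem for minimal AF equivalence relations on Cantor sets}, J. Math. Soc. Japan 60 (2008).

\bibitem{MR} J. Melleray and S. Robert, \emph{From invariant measures to orbit equivalence, via locally finite groups}, arXiv:2109.04701.

\bibitem{SS} S. Schneider and B. Seward, \emph{Locally nilpotent groups and hyperfinite equivalence relations}, arXiv:1308.5853.

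\bibitem{T} J. Tits, \emph{Free subgroups in linear groups}, J. Algebra 20 (1972).

\bibitem{W} B. A. F. Wehrfritz, \emph{Infinite Linear Groups}, Springer, 1973.

\bibitem{Y} T. Yamauchi, \emph{Asymptotic property C of the countable direct sum of the integers}, Topology Appl. 184 (2015).

\end{thebibliography}

\end{document}
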